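\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Local stability implies global stability for the Ricker map\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the delayed Ricker equation $x_{k+1}=x_ke^{\alpha-x_{k-d}}$ with $\alpha>0$ and an integer $d\ge0$. According to a 1976 conjecture of Levin and May, its positive equilibrium attracts every positive solution whenever it is locally stable. This was known for $d=0$ and, by a computer aided proof, for $d=1$. We prove the conjecture for all $d\ge2$. Thus the equilibrium is globally stable exactly when $\alpha\le2\cos\frac{d\pi}{2d+1}$. The proof compares solutions with a family of closed plane curves. Its estimates are uniform in $d$ and can be checked with a pocket calculator.
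\end{abstract}

\section{Introduction}

Ricker's model $x_{k+1}=x_ke^{\alpha-x_k}$ of stock and recruitment dates from 1954 \cite{Ricker}. Its equilibrium $\alpha$ is locally stable for $0<\alpha\le2$, and in this whole range it attracts all positive solutions, see e.g.\ \cite{FGV}. Levin and May \cite{LM} let the density dependence act after $d$ generations:
\begin{equation}\label{eq:ricker}
x_{k+1}=x_ke^{\alpha-x_{k-d}}.
\end{equation}
The positive solutions of \eqref{eq:ricker} correspond to the orbits in $\R_+^{d+1}=(0,\infty)^{d+1}$ of the $(d+1)$-dimensional Ricker map
\[
R_{d+1}(x_0,\dots,x_d)=(x_1,\dots,x_d,x_de^{\alpha-x_0}).
\]
Levin and May found that the fixed point $\underline\alpha=(\alpha,\dots,\alpha)$ is linearly asymptotically stable precisely for $0<\alpha<\alpha_d$, where
\[
\alpha_d=2\cos\frac{d\pi}{2d+1}=2\sin\frac{\pi}{4d+2},
\]
and they conjectured that it is globally stable whenever it is locally stable. There is no general principle behind such a statement: the corresponding claim for Clark's equation is false \cite{JLP}.

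Liz, Tkachenko and Trofimchuk \cite{LTT} proved global stability for $\alpha<\frac3{2(d+1)}$. Tkachenko and Trofimchuk \cite{TT} extended the range to
\begin{equation}\label{eq:TT}
\alpha<\frac{3}{2(d+1)}+\frac1{2(d+1)^2}.
\end{equation}
This leaves a gap for every $d\ge1$; for $d=2$ it is the interval from $0.555\ldots$ to $0.618\ldots$. Bartha, Garab and Krisztin \cite{BGK} closed the gap for $d=1$. They proved that $\underline\alpha$ is a globally stable fixed point of $R_2$ for $0<\alpha\le1=\alpha_1$, using the Neimark--Sacker normal form and rigorous computations on graphs. Similar techniques later settled the delayed logistic map in dimensions two and three \cite{Dudas,DK}. For recent work on \eqref{eq:ricker} with stocking see \cite{AK,AC}. We know of no earlier proof of the conjecture for any $d\ge2$.

The continuous counterpart of the problem is Wright's conjecture \cite{Wright}. It was proved with computer assistance by van den Berg and Jaquette \cite{BJ}, building on B\'anhelyi, Csendes, Krisztin and Neumaier \cite{BCKN}. That proof rests on a reduction to periodic orbits. We use neither this reduction nor the result.

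Our main result is the full conjecture, with the critical parameter included.

\begin{theorem}\label{thm:main}
Let $d\ge0$ be an integer. If $0<\alpha\le\alpha_d$, then $\underline\alpha$ is a locally stable fixed point of $R_{d+1}$, and $R_{d+1}^n(x)\to\underline\alpha$ as $n\to\infty$ for all $x\in\R_+^{d+1}$. If $\alpha>\alpha_d$, then $\underline\alpha$ is unstable.
\end{theorem}

For $d=0$ and $d=1$ we quote the results mentioned above. For $d\ge2$ we prove the theorem in the whole range of $\alpha$; the new part is where $\alpha\le\alpha_d$ and \eqref{eq:TT} fails.

The paper is organised in four further sections. Section~\ref{sec:trap} reduces the problem to bounded solutions on $\Z$ and confines these to a region that does not depend on $d$. The estimates there are of the kind used by Wright \cite{Wright} for his $3/2$ theorem. In Section~\ref{sec:comp} we project the solutions to a plane and describe closed curves, called barriers, which the projection cannot touch from inside. The idea of comparing planar projections of solutions of a delay equation comes from Kaplan and Yorke \cite{KY}, and the last step of our comparison is a discrete relative of Kolmogorov's comparison theorem \cite{Kol}. In Section~\ref{sec:family} we construct, by harmonic balance, a connected family of barriers. In Section~\ref{sec:end} we check that its largest member surrounds the region of Section~\ref{sec:trap}. The family shrinks to a point, and the theorem follows. The same family serves near the fixed point and far from it, so no center manifold reduction is needed.

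\subsection*{Notations and definitions}
A fixed point is \emph{locally stable} if it is stable in the sense of Lyapunov. It is \emph{globally stable} if, in addition, it attracts every point of $\R_+^{d+1}$. We write $a_+=\max\{a,0\}$ and $u(y)=e^y-1$. The closed disc in $\C$ with center $c$ and radius $\delta$ is $D(c,\delta)$. Decimal bounds are always rounded in the safe direction.

Three elementary facts will be used. If $f$ is convex, nonnegative and integrable on $[0,\infty)$, then the trapezoidal rule gives
\begin{equation}\label{eq:trap}
\frac\alpha2f(0)+\alpha\sum_{j\ge1}f(j\alpha)\ge\int_0^\infty f(s)\,ds .
\end{equation}
For $z,z'\in\C\setminus\{0\}$ we have
\begin{equation}\label{eq:polar}
|z-z'|^2\le(|z|-|z'|)^2+|z||z'|(\arg z-\arg z')^2 .
\end{equation}
Finally, for $\delta<|c|$ the map $z\mapsto1/z$ sends $D(c,\delta)$ onto
\begin{equation}\label{eq:inv}
D\left(\frac{\bar c}{|c|^2-\delta^2},\ \frac{\delta}{|c|^2-\delta^2}\right).
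\end{equation}
Until the final proof in Section~\ref{sec:end} we assume $d\ge2$ and $0<\alpha\le\alpha_d$. In particular $\alpha^2<0.382$.

\section{A trapping region}\label{sec:trap}

The substitution $x_k=\alpha e^{y_k}$ turns \eqref{eq:ricker} into
\begin{equation}\label{eq:y}
y_{k+1}-y_k=-\alpha u(y_{k-d}).
\end{equation}
A solution of \eqref{eq:y} defined for all $k\in\Z$ is called \emph{entire}.

\begin{lemma}\label{lem:reduce}
If zero is the only bounded entire solution of \eqref{eq:y}, then $\underline\alpha$ is globally stable.
\end{lemma}

\begin{proof}
Let $|y_k|\le R$ for $-d\le k\le0$. All later increments are less than $\alpha$. If $k\ge d$ and $y_k\ge d\alpha$, then $y_{k-d}\ge0$, so $y_{k+1}\le y_k$. Hence $y_k\le C:=R+(d+1)\alpha$ for all $k\ge-d$. The increments are then at least $-c$ with $c=\alpha u(C)$, and the same argument gives $y_k\ge-R-(d+1)c$.

These solutions tend to $0$ uniformly. Otherwise there would be such solutions $y^{(n)}$ and times $k_n\to\infty$ with $\inf_n|y^{(n)}_{k_n}|>0$, and a subsequence of the shifts $(y^{(n)}_{k_n+k})_k$ would converge pointwise to a nonzero bounded entire solution. Uniform convergence and continuous dependence on finite time intervals also give local stability.
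\end{proof}

Suppose from now on that \eqref{eq:y} has a nonzero bounded entire solution. Let $\Omega$ be the closure of the set of its shifts in the product topology. This is a compact, shift invariant set of entire solutions. Put
\[
S=\{(y_0,y_1):y\in\Omega\},\qquad M=\max_{y\in\Omega}y_0,\qquad m=-\min_{y\in\Omega}y_0 .
\]
Our goal is the contradiction $S=\{(0,0)\}$. A bounded entire solution that does not change sign is monotone, and both of its limits are zeros of $u$, so it vanishes. Therefore $M>0$ and $m>0$. With $A=1-e^{-m}$ and $B=e^M-1$, every $y\in\Omega$ satisfies
\begin{equation}\label{eq:incr}
-\alpha B\le y_{k+1}-y_k\le\alpha A,\qquad y_{d+1}=y_0-\alpha\sum_{j=0}^du(y_{-j}).
\end{equation}

\begin{lemma}\label{lem:box}
We have $M\le0.58$, $m\le0.98$ and $A\le5/8$.
\end{lemma}

\begin{proof}
Let $\tau=(d+\frac12)\alpha$, $T=(d+1)\alpha$ and $\delta=\frac\alpha2-0.064\alpha^2$. From $\alpha+\alpha^3/24\le2\arcsin\frac\alpha2\le\frac\pi{2d+1}$ we get
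\begin{equation}\label{eq:tau}
\tau\le\frac{\pi/2}{1+\alpha^2/24}\le\frac\pi2-0.064\alpha^2,\qquad T\le\frac\pi2+\delta<1.856 .
\end{equation}

\emph{Step 1.} We show that
\begin{equation}\label{eq:M}
M\le0.58+0.9\left(A-\tfrac58\right)_+ .
\end{equation}
Choose $y\in\Omega$ with $y_{d+1}=M$. Then $y_0\le0$, since $y_{d+1}\ge y_d$. By \eqref{eq:incr}, $M\le TA$, which settles the case $T\le0.9$.

Let $T>0.9$. Since $y_{-j}\ge y_0-j\alpha A$, we have
\[
M\le y_0+T-K(A)e^{y_0}\le T-1-\log K(A)=:\Phi(A),\qquad K(A)=\alpha\sum_{j=0}^de^{-j\alpha A}.
\]
The derivative $\Phi'(A)$ is a mean of $0,\alpha,\dots,d\alpha$ with decreasing weights, so $0\le\Phi'\le d\alpha/2<0.9$. It remains to show that $\Phi(5/8)\le0.58$. The function $\ell(x)=\log(\sinh x/x)$ satisfies $x^2/6-x^4/180\le\ell(x)\le x^2/6$. Summing the geometric series and using $5T/16\le0.58$, we obtain
\begin{align*}
\Phi(\tfrac58)&=T-1-\log T+\tfrac5{16}(T-\alpha)-\ell(\tfrac{5T}{16})+\ell(\tfrac{5\alpha}{16})
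\le h(T)-\tfrac5{16}\alpha+0.0163\alpha^2,\\
h(T)&=\tfrac{21}{16}T-1-\log T-0.016T^2 .
\end{align*}
The function $h$ increases on $[0.9,1.856]$. Moreover $h(\pi/2)\le0.5707$, $h'(\pi/2)\le0.6257$, and $h''\le0.374$ to the right of $\pi/2$. So $h(T)\le0.5707+0.6257\delta+0.187(\alpha/2)^2$, and
\[
\Phi(\tfrac58)\le0.5707+0.0004\alpha+0.0231\alpha^2<0.58 .
\]

\emph{Step 2.} With $\kappa=B/M\ge1$ we show that
\begin{equation}\label{eq:m}
m\le\mu(M):=(1.547+0.048\kappa)B-\frac M2 .
\end{equation}
Choose $y\in\Omega$ with $y_{d+1}=-m$. Then $y_0\ge0$. If $T\le1$, then $m\le TB\le B\le\mu(M)$.

Let $T>1$ and $v=M-y_0\in[0,M]$. We have $y_{-j}\le M-(v-j\alpha B)_+$, and $u$ lies below its chord on $[0,M]$. Hence $u(y_{-j})\le B-\kappa(v-j\alpha B)_+$. The positive part vanishes for $j>d$, because $TB>M$. By \eqref{eq:incr} and \eqref{eq:trap},
\[
m\le v-M+TB-\kappa\left(\frac{\alpha v}2+\frac{v^2}{2B}\right)
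\le TB-M+\frac M2\left(1-\frac{\kappa\alpha}2\right)^2
=\left(\tau+\frac{\kappa\alpha^2}8\right)B-\frac M2 .
\]
By \eqref{eq:tau}, the last bracket is at most $\frac\pi2+0.382(\frac\kappa8-0.064)\le1.547+0.048\kappa$.

\emph{Step 3.} The function $\mu$ is increasing, $0.97<\mu(0.58)<0.98$, and $1-e^{-0.98}<5/8$. So it suffices to prove $M\le0.58$. By \eqref{eq:M}, $M<0.92$. On $[0.58,0.92]$ we have $B\le1.51$, $\kappa\le1.641$ and $\kappa'\le e^M/2\le1.26$, whence
\[
\mu'=\mu+(1.547+0.048\kappa)+\tfrac12(M-1)+0.048\kappa'B\le\mu+1.68 .
\]
Thus $(1-e^{-\mu})'\le2.65e^{-0.97}<1.1$ on this interval. If $M>0.58$, then \eqref{eq:m} gives $A\le\frac58+1.1(M-0.58)$. Now \eqref{eq:M} yields $M-0.58\le0.99(M-0.58)$, which is impossible.
\end{proof}

We shall need to cut two corners off the square provided by Lemma~\ref{lem:box}. Define
\begin{gather*}
H=\left\{(\xi,\zeta)\in[-0.98,0.58]^2:\ \zeta+\xi\le0.843,\ \ \zeta-0.6\xi\le0.725\right\},\\
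\Pi(\xi,\zeta)=\left(\zeta+\tfrac\alpha2u(\xi),\ \zeta-\tfrac\alpha2u(\xi)\right).
\end{gather*}
The map $\Pi$ is continuous and injective.

\begin{proposition}\label{prop:hex}
$S\subseteq\Pi(H)$.
\end{proposition}

\begin{proof}
For $y\in\Omega$ let $\xi=y_0$ and $\zeta=(y_d+y_{d+1})/2$. Then $(y_d,y_{d+1})=\Pi(\xi,\zeta)$, and $(\xi,\zeta)$ lies in the square. We check the two other inequalities. Let $J$ be the integer part of $8|\xi|/(5\alpha)$.

If $\xi\ge0$, put $f(s)=u(\xi-\frac58s)_+$. Then $u(y_{-j})\ge f(j\alpha)$ for $0\le j\le J$, and \eqref{eq:trap} gives
\[
\zeta=y_{d-J}-\frac\alpha2u(y_0)-\alpha\sum_{j=1}^Ju(y_{-j})\le0.58-1.6(e^\xi-1-\xi).
\]
Hence $\zeta+\xi\le0.58+2.6\log\frac{13}8-1<0.843$. The other inequality is trivial here.

If $\xi<0$, put $f(s)=|u(\xi)|\bigl(1-\frac{5s}{8|\xi|}\bigr)_+$. By the convexity of $u$, we have $u(y_j)\le u(\xi+\frac58j\alpha)\le-f(j\alpha)$ for $0\le j\le J$. So
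\[
\zeta=y_{d+1+J}+\frac\alpha2u(y_0)+\alpha\sum_{j=1}^Ju(y_j)\le0.58-0.8\,\xi u(\xi).
\]
With $x=-\xi\in(0,1)$ this gives $\zeta-0.6\xi\le0.58+x(0.8e^{-x}-0.2)$. The last term is concave on $[0,1]$. At $x=0.56$ its value is below $0.144$ and its derivative lies in $(0,0.0011)$, so it never exceeds $0.145$. Again the other inequality is trivial.
\end{proof}

\section{Waves and barriers}\label{sec:comp}

\subsection*{The curve of a wave}
We write real $2\pi$-periodic functions as $f(t)=f_0+2\re\sum_{j\ge1}f_je^{ijt}$.

\begin{lemma}\label{lem:uni}
Assume that $f_1>0$ and $\sum_{j\ge2}j^2|f_j|<f_1$. Then $f$ has exactly two critical points modulo $2\pi$, a minimum $t_-\in(-\frac{3\pi}2,-\frac\pi2)$ and a maximum $t_+\in(-\frac\pi2,\frac\pi2)$. They satisfy $f_1|\sin t_\pm|\le\sum_{j\ge2}j|f_j|$.
\end{lemma}

\begin{proof}
We have $|f'+if''+2f_1(\sin t+i\cos t)|\le2\sum_{j\ge2}j^2|f_j|<2f_1$. At a zero of $f'$ this implies $f''\cos t<0$. So $f'$ has no zero with $\cos t=0$, and at most one in each of the two intervals. The last claim follows from $f'(t_\pm)=0$.
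\end{proof}

\begin{definition}
A function $f$ as in Lemma~\ref{lem:uni} is a \emph{wave} if also $\sum_{j\ge2}j|f_j|\le0.362f_1$.
\end{definition}

For a wave,
\begin{equation}\label{eq:ext}
|t_+|\le0.371,\qquad|t_-+\pi|\le0.371,
\end{equation}
so both intervals of monotonicity are longer than $0.7\pi$.

Fix a \emph{step} $\theta\in(0,\pi/5]$ and consider the closed curve $\Gamma_f(t)=(f(t),f(t+\theta))$. Put
\[
[j]=\frac{\sin(j\theta/2)}{\sin(\theta/2)},\qquad c_j=\frac{\cos(j\theta/2)}{\cos(\theta/2)},\qquad\nu_j=\max\{|[j]|,|c_j|\}.
\]
Then $\nu_j\le j$ for all $j\ge2$. For $2\le j\le9$ we have $\nu_j=[j]$, and $[j]$ decreases in $\theta$. In particular,
\begin{equation}\label{eq:qint}
[3],[7]\ge2.61,\qquad[4],[6]\ge3.07,\qquad[5]\ge3.23,\qquad[8]\ge1.9,\qquad[9]\ge1 .
\end{equation}
The real linear isomorphism $\R^2\to\C$,
\[
(a_0,a_1)\mapsto\frac{a_0+a_1}{2\cos(\theta/2)}-i\,\frac{a_1-a_0}{2\sin(\theta/2)},
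\]
sends $\Gamma_f(t-\theta/2)$ to
\begin{equation}\label{eq:V}
\begin{split}
V_f(t)&=\frac{f_0}{\cos(\theta/2)}+2f_1e^{it}+E_f(t),\\
E_f(t)&=2\sum_{j\ge2}\left(c_j\re(f_je^{ijt})+i[j]\im(f_je^{ijt})\right).
\end{split}
\end{equation}
Clearly
\begin{equation}\label{eq:E}
|E_f(t)|\le2\sum_{j\ge2}\nu_j|f_j|,\qquad|E_f(t')-E_f(t)|\le2|e^{it'}-e^{it}|\sum_{j\ge2}j^2|f_j| .
\end{equation}
By the second estimate, $\Gamma_f$ is a Jordan curve for every wave $f$. We denote by $K_f$ the compact region that it bounds.

\begin{lemma}\label{lem:geom}
Let $f$ be a wave. Both coordinates of a point of $K_f$ lie in the range of $f$. If $f'(t)\ge0$, then
\[
(f(t),a)\in K_f\ \Rightarrow\ a\le f(t+\theta),\qquad(a,f(t))\in K_f\ \Rightarrow\ a\ge f(t-\theta).
\]
If $f'(t)\le0$, the two conclusions are reversed. For points of $\inte K_f$ they are strict.
\end{lemma}

\begin{proof}
The first claim is clear. For $t\in(t_-,t_+)$ let $t^*\in(t_+,t_-+2\pi)$ be given by $f(t^*)=f(t)$. The vertical line with abscissa $f(t)$ meets $\Gamma_f$ only at the heights $f(t+\theta)$ and $f(t^*+\theta)$. Hence its intersection with $K_f$ lies between them. Likewise, the horizontal line at height $f(t)$ meets $K_f$ only between the abscissas $f(t-\theta)$ and $f(t^*-\theta)$.

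The differences $f(t+\theta)-f(t^*+\theta)$ and $f(t^*-\theta)-f(t-\theta)$ are continuous in $t$, and they do not vanish because the curve is simple. When $t^*-t=\theta$, they equal $f(t^*)-f(t^*+\theta)$ and $f(t)-f(t-\theta)$. These are positive since $2\theta<0.7\pi$. So both differences are always positive.

For $t=t_\pm$ each line meets $K_f$ in a single point of $\Gamma_f$. Strictness holds because the endpoints of the segments lie on $\Gamma_f$.
\end{proof}

\subsection*{The comparison principle}

\begin{definition}\label{def:barrier}
A wave $Y$, together with a step $\theta\in(0,\pi/5]$, is a \emph{barrier} if there are a wave $Z$ and numbers $\varphi\in\R$, $\beta>0$ such that
\begin{enumerate}
\item[(B1)] $Y(s+\varphi+\frac\theta2)-Y(s+\varphi-\frac\theta2)=-\alpha u(Z(s))$ for all $s$;
\item[(B2)] $K_Y\subset\inte K_Z$, both regions being formed with the step $\theta$;
\item[(B3)] $(d+\frac12)\theta\le\min\{\frac\pi2,\varphi-\beta\}$ and $|\varphi-\frac\pi2|+\frac\theta2\le0.357$;
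\item[(B4)] $Y(s+\beta)>Z(s)$ if $|s+\frac\pi2|\le0.73$, and $Y(s+\beta)<Z(s)$ if $|s-\frac\pi2|\le0.73$.
\end{enumerate}
\end{definition}

The delay enters only through the first inequality in (B3). This is why all $d\ge2$ can be treated together.

\begin{proposition}\label{prop:comp}
If $Y$ is a barrier and $S\subseteq K_Y$, then $S\subset\inte K_Y$.
\end{proposition}

\begin{proof}
Suppose that $(y_0,y_1)=(Y(t),Y(t+\theta))$ for some $y\in\Omega$ and $t\in\R$. Put $s=t+\theta/2-\varphi$. By \eqref{eq:y} and (B1), $y_{-d}=Z(s)$. Assume first that $Z'(s)\ge0$.

All pairs $(y_k,y_{k+1})$ lie in $\inte K_Z$ by (B2). So Lemma~\ref{lem:geom} gives
\[
y_{-d-1}>Z(s-\theta),\qquad y_{-d+1}<Z(s+\theta).
\]
Applying \eqref{eq:y} and (B1) once more, we get
\[
y_0-y_{-1}<Y(t)-Y(t-\theta),\qquad y_2-y_1>Y(t+2\theta)-Y(t+\theta).
\]
That is, $y_{-1}>Y(t-\theta)$ and $y_2>Y(t+2\theta)$. The pairs $(y_{-1},y_0)$ and $(y_1,y_2)$ belong to $K_Y$, so Lemma~\ref{lem:geom} forces $Y'(t)>0>Y'(t+\theta)$. After changing $t$ by a multiple of $2\pi$ we therefore have $t<t_+<t+\theta$, where $t_\pm$ refer to $Y$. By \eqref{eq:ext} and (B3),
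\[
|s+\tfrac\pi2|\le0.371+0.357<0.73,\qquad t-d\theta>t_+-0.6\pi>t_- .
\]

We claim that $y_{-j}\ge Y(t-j\theta)$ for $0\le j\le d$. This holds for $j=0$. If it holds for some $j<d$, then $y_{-j}=Y(t')$ with $t'\in[t-j\theta,t_+]$. Lemma~\ref{lem:geom} then gives $y_{-j-1}\ge Y(t'-\theta)\ge Y(t-(j+1)\theta)$, as required.

Finally, (B3) shows that
\[
t_-<s<s+\beta\le s+\varphi-(d+\tfrac12)\theta=t-d\theta<t_+ .
\]
Hence $Z(s)=y_{-d}\ge Y(t-d\theta)\ge Y(s+\beta)$, contrary to (B4).

If $Z'(s)\le0$, the inequalities between the values of $y$, $Y$ and $Z$ are all reversed. We find $t<t_-+2\pi<t+\theta$, $|s-\frac\pi2|<0.73$ and $Z(s)\le Y(s+\beta)$, again contrary to (B4).
\end{proof}

\section{A family of barriers}\label{sec:family}

We look for $Z$ such that $e^Z$ is a trigonometric polynomial with mean $1$. Then (B1) can be solved for $Y$ term by term. We arrange that the second harmonics of $Y$ and $Z$ agree, that the higher ones nearly agree, and that the first harmonic of $Y$ is slightly smaller than that of $Z$.

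\subsection*{The function $Z$}
The construction has two parameters,
\[
0<r\le0.55,\qquad\lambda\in\mathcal D:=D(0.97+0.04i,\ 0.1).
\]
Put $\rho=r^2\le0.3025$ and $\eta=\rho/8$, so that $1-\eta>0.962$. Let
\[
p=\frac1{2+i\lambda},\qquad\gamma_2=p-\frac12=-\frac{i\lambda p}2,\qquad\gamma_3=-\frac14\left(p-\frac13\right),
\]
and define
\[
g(w)=w+\gamma_2w^2+\gamma_3w^3,\qquad e^{g(w)}=\sum_{j\ge0}p_jw^j,\qquad P(w)=\sum_{j=0}^9p_jw^j .
\]
The recursion $jp_j=p_{j-1}+2\gamma_2p_{j-2}+3\gamma_3p_{j-3}$ gives $p_0=p_1=1$ and
\begin{equation}\label{eq:pj}
p_2=p,\qquad p_3=-3\gamma_3=\frac{1-i\lambda}4\,p,\qquad p_4=\frac{\gamma_2p}2,\qquad p_5=\frac14\left(\gamma_2^2-\frac1{20}\right).
\end{equation}
We have $|P(re^{it})|^2=q_0+2\re\sum_{j=1}^9q_jr^je^{ijt}$, where
\begin{equation}\label{eq:qj}
q_j=\sum_{k=0}^{9-j}p_{j+k}\bar p_k\rho^k .
\end{equation}

\begin{lemma}\label{lem:coef}
Let $p^*=0.411-0.203i$. Then $|p-p^*|\le0.022$, $|p|\ge0.436$, $|\gamma_2|\le0.244$ and $|\gamma_3|\le0.06$. The following upper bounds hold:
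\[
\begin{array}{c|cccccccc}
j&2&3&4&5&6&7&8&9\\\hline
|p_j|&0.481&0.18&0.0587&0.0274&0.0148&0.0056&0.0023&0.0009\\
|q_j|& &0.2&0.068&0.033&0.017&0.007&0.003&0.001
\end{array}
\]
Moreover $|q_3-p_3-\rho p_4|\le0.0013$. On the closed unit disc $P$ has no zero, and $\log P(w)=g(w)+\sum_{j\ge10}\gamma_jw^j$ with $|\gamma_j|\le0.002$.
\end{lemma}

\begin{proof}
Since $2+i\lambda\in D(1.96+0.97i,0.1)$, the first estimate follows from \eqref{eq:inv}. It gives the bounds on $p$, $\gamma_2$ and $\gamma_3$. The bounds on $p_3,p_4,p_5$ follow from \eqref{eq:pj}, and those on $p_6,\dots,p_9$ from
\[
j|p_j|\le|p_{j-1}|+0.488|p_{j-2}|+0.18|p_{j-3}| .
\]
Inserting them in \eqref{eq:qj} gives the estimates involving $q_j$.

Summing the last inequality over $j\ge10$, we find that $\Sigma=\sum_{j\ge10}|p_j|$ satisfies $10\Sigma\le1.668\Sigma+0.0041$. So $\Sigma<0.0005$. For $|w|\le1$ we get $|Pe^{-g}-1|\le\Sigma e^{1.304}<0.0019$, hence $|\log(Pe^{-g})|\le0.002$. This logarithm is $O(w^{10})$, and Cauchy's estimate completes the proof.
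\end{proof}

Set $b=-\log q_0$ and
\[
Z(t)=b+\log|P(re^{it})|^2 .
\]
Then $Z_0=b$, $Z_1=r$, $Z_j=0$ for $4\le j\le9$, and $Z_j=\gamma_jr^j$ for the other $j\ge2$. Furthermore,
\begin{equation}\label{eq:uZ}
u(Z(t))=\frac2{q_0}\re\sum_{j=1}^9q_jr^je^{ijt}.
\end{equation}

\subsection*{The function $Y$}
We need the moduli and arguments of the three numbers $1+\rho X_j$, where
\[
X_1=\frac{q_1-1}\rho,\qquad X_2=\frac{q_2/p-1}\rho,\qquad X_3=\frac{p_4}{p_3}.
\]

\begin{lemma}\label{lem:X}
The following enclosures hold:
\[
\begin{array}{c|cccc}
j&\re X_j&-\im X_j&(|1+\rho X_j|-1)/\rho&-\arg(1+\rho X_j)/\rho\\\hline
1&[0.387,0.455]&[0.179,0.245]&[0.387,0.465]&[0.157,0.245]\\
2&[0.216,0.304]&[0.198,0.287]&[0.216,0.317]&[0.181,0.287]\\
3&[0.070,0.133]&[0.265,0.327]&[0.070,0.150]&[0.254,0.327]
\end{array}
\]
\end{lemma}

\begin{proof}
By \eqref{eq:pj}, $p_3/p\in D(0.26-0.2425i,0.025)$. Formula \eqref{eq:qj} and Lemma~\ref{lem:coef} give
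\[
\left|X_1-p-\rho|p|^2\frac{p_3}p\right|\le0.0011,\qquad0\le\rho|p|^2\le0.07,\qquad\left|X_2-\frac{p_3}p\right|\le0.019 .
\]
Next, \eqref{eq:pj} gives $1/X_3=1+i(\lambda+2/\lambda)$. Two applications of \eqref{eq:inv} show that
\[
1/X_3\in D(1.0458+3.0504i,\ 0.3146),\qquad X_3\in D(0.1015-0.2962i,\ 0.0307).
\]
This proves the first two columns. The others follow because, for $X=x-ix'$ with $x,x'>0$,
\[
1+\rho x\le|1+\rho X|\le1+\rho x+\tfrac12\rho^2x'^2,\qquad-\arg(1+\rho X)=\arctan\frac{\rho x'}{1+\rho x}.\qedhere
\]
\end{proof}

Define
\[
\psi=-\arg q_1,\qquad\varphi=\frac\pi2-\psi,\qquad N=\frac{1-\eta}{|q_1|},\qquad\omega=\frac1{Nq_0},\qquad\theta=2\arcsin\frac{\alpha\omega}2 .
\]
Lemma~\ref{lem:X} yields
\begin{equation}\label{eq:psi}
0.157\rho\le\psi\le\frac{0.245\rho}{1+0.387\rho},\qquad N\le1,\qquad rN\le\frac{r(1-\rho/8)}{1+0.387\rho}\le0.474 .
\end{equation}
Since $q_0\ge1+\rho+0.19\rho^2$ and
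\[
\left(1-\tfrac\rho3\right)\left(1-\tfrac\rho8\right)(1+\rho+0.19\rho^2)\ge1+0.465\rho\ge|q_1|,
\]
we have $\omega\le1-\rho/3$. So $\theta$ is well defined. The convexity of $\arcsin$ on $[0,1]$ and $\alpha\le\alpha_d$ give
\begin{equation}\label{eq:theta}
0<\theta\le\left(1-\frac\rho3\right)\frac\pi{2d+1}<\frac\pi5 .
\end{equation}

Let $Y$ be the trigonometric polynomial with coefficients
\begin{equation}\label{eq:Y}
Y_0=b,\qquad Y_j=\frac{ie^{-ij\varphi}}{[j]}\,Nq_jr^j\quad(1\le j\le9).
\end{equation}
By \eqref{eq:uZ} and $2\sin(\theta/2)=\alpha/(Nq_0)$, condition (B1) holds. With $\Lambda_j=Ne^{ij\psi}(1+\rho X_j)$ for $j=2,3$, the first three coefficients satisfy
\begin{equation}\label{eq:Y123}
\begin{gathered}
Y_1=(1-\eta)r,\qquad Y_2=-\frac{i\Lambda_2p}{2\cos(\theta/2)}\,r^2,\\
[3](Z_3-Y_3)=\left(\Bigl(\Lambda_3-\frac{[3]}3\Bigr)p_3+Ne^{3i\psi}(q_3-p_3-\rho p_4)\right)r^3 .
\end{gathered}
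\end{equation}
Thus $Y_2=Z_2$ if and only if
\[
\lambda=F(r,\lambda):=\frac{\Lambda_2}{\cos(\theta/2)}.
\]
In this case we call the pair $(r,\lambda)$ \emph{balanced}.

\begin{lemma}\label{lem:cont}
For every $r_1\in(0,0.55)$ there is a connected set of balanced pairs that contains a pair with $r=r_1$ and a pair with $r=0.55$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:X},
\begin{equation}\label{eq:Lambda}
\begin{aligned}
1\ge|\Lambda_2|&\ge\frac{(1-\rho/8)(1+0.216\rho)}{1+0.465\rho}\ge0.898,&\quad0\le\arg\Lambda_2&\le0.309\rho\le0.094,\\
1\ge|\Lambda_3|&\ge\frac{(1-\rho/8)(1+0.07\rho)}{1+0.465\rho}\ge0.861,&\quad0\le\arg\Lambda_3&\le0.481\rho\le0.146 .
\end{aligned}
\end{equation}
Hence $0.898\le|F|\le1.052$ and $0\le\arg F\le0.094$. The center of $\mathcal D$ has modulus $0.9708\ldots$ and argument $0.0412\ldots$. By \eqref{eq:polar}, its squared distance from $F$ is at most $0.082^2+1.022\cdot0.053^2<0.01$. So $F$ maps $[r_1,0.55]\times\mathcal D$ continuously into $\mathcal D$.

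Now apply Browder's theorem \cite{Browder} (see also \cite{SS}): if $I$ is a compact interval, $C\subset\R^n$ is nonempty, compact and convex, and $F:I\times C\to C$ is continuous, then $\{(r,x):F(r,x)=x\}$ has a connected component whose projection to $I$ is onto.
\end{proof}

\subsection*{Verification of the barrier conditions}

\begin{lemma}\label{lem:sums}
For a balanced pair, $Y$ and $Z$ are waves, and
\begin{alignat*}{2}
\sum_{j\ge2}j^2|Z_j|&\le0.704r,&\qquad\sum_{j\ge3}j|Y_j|&\le0.079r,\\
\sum_{j\ge2}\nu_j|Z_j-Y_j|&\le0.083r^3,&\qquad\sum_{j\ge2}|Z_j-Y_j|&\le0.029r^3 .
\end{alignat*}
\end{lemma}

\begin{proof}
We treat three ranges of $j$. For $j\ge10$ we have $Y_j=0$ and $|Z_j|\le0.002r^j$, so
\[
\sum_{j\ge10}|Z_j|\le0.0001r^3,\qquad\sum_{j\ge10}j|Z_j|\le0.001r^3,\qquad\sum_{j\ge10}j^2|Z_j|\le0.003r .
\]
For $4\le j\le9$ we have $Z_j=0$, and $[j]|Y_j|\le0.474\cdot0.55^{j-4}|q_j|r^3$ by \eqref{eq:psi} and \eqref{eq:Y}. Lemma~\ref{lem:coef} and \eqref{eq:qint} give, with all sums over $4\le j\le9$,
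\begin{alignat*}{2}
\sum[j]|Y_j|&\le0.044r^3,&\qquad\sum|Y_j|&\le0.0143r^3,\\
\sum j|Y_j|&\le0.0624r^3,&\qquad\sum j^2|Y_j|&\le0.28r^3 .
\end{alignat*}
For $j=3$ we get $|Y_3|\le0.02r$ in the same way. Since $0.87\le[3]/3\le1$, formulae \eqref{eq:polar} and \eqref{eq:Lambda} give $|\Lambda_3-[3]/3|\le(0.139^2+0.146^2)^{1/2}<0.202$. By \eqref{eq:Y123},
\[
[3]|Z_3-Y_3|\le(0.202\cdot0.18+0.0013)r^3\le0.038r^3 .
\]
Finally, $Y_2=Z_2$, $|Z_2|\le0.1342r$ and $|Z_3|\le0.01815r$. Adding up gives the four estimates. It also gives
\begin{equation}\label{eq:Ysums}
\sum_{j\ge2}j|Z_j|\le0.352r,\qquad\sum_{j\ge2}j|Y_j|\le0.348r,\qquad\sum_{j\ge2}j^2|Y_j|\le0.802r .
\end{equation}
As $Z_1=r$ and $Y_1>0.962r$, both functions are waves.
\end{proof}

\begin{proposition}\label{prop:barrier}
For every balanced pair, $Y$ with the step $\theta$ is a barrier.
\end{proposition}

\begin{proof}
We take $\beta=0.27\rho$. Condition (B1) holds by construction.

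(B2). For $t,t'\in\R$ let $\chi=|e^{it'}-e^{it}|$. Since $Y_0=Z_0$, formula \eqref{eq:V} gives
\[
V_Z(t')-V_Y(t)=2r\left(e^{it'}-(1-\eta)e^{it}\right)+\bigl(E_Z(t')-E_Z(t)\bigr)+E_{Z-Y}(t).
\]
The first term has modulus $2r\sqrt{(1-\eta)\chi^2+\eta^2}$. By \eqref{eq:E} and Lemma~\ref{lem:sums}, the sum of the other two has modulus at most $2r(0.704\chi+0.664\eta)$. This is strictly smaller, by the Cauchy--Schwarz inequality and
\[
\frac{0.704^2}{0.962}+0.664^2<0.96 .
\]
For fixed $t$, the closed curve $t'\mapsto V_Z(t')-V_Y(t)$ therefore avoids $0$ and winds around it as often as the first term does, namely once. So $\Gamma_Y\subset\inte K_Z$, and the Jordan curve theorem gives $K_Y\subset\inte K_Z$.

(B3). By \eqref{eq:psi} and \eqref{eq:theta},
\begin{gather*}
(d+\tfrac12)\theta\le\frac\pi2-\frac\pi6\rho\le\frac\pi2-0.515\rho\le\varphi-\beta,\\
\psi+\frac\theta2\le0.245\rho+\frac\pi{10}\left(1-\frac\rho3\right)\le0.357 .
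\end{gather*}

(B4). Let $|\sigma|\le0.82$. Since $\gamma_2\in D(-0.089-0.203i,0.022)$, we have
\[
|\im(\gamma_2e^{2i\sigma})|\le0.111+0.203|\cos2\sigma| .
\]
Differentiating $Y$ and using Lemma~\ref{lem:sums}, we obtain
\[
\pm\frac{Y'(\sigma\mp\pi/2)}{2r}\ge0.962\cos\sigma-1.1\,(0.111+0.203|\cos2\sigma|)-0.079 .
\]
The function $c\mapsto0.962c-0.2233|2c^2-1|$ increases on $[\cos0.82,1/\sqrt2]$ and is concave on $[1/\sqrt2,1]$. It exceeds $0.64$ at $c=\cos0.82$ and at $c=1$, hence on all of $[\cos0.82,1]$. So the right-hand side above is at least $0.438$.

Now let $s=\sigma\mp\pi/2$ with $|\sigma|\le0.73$. As $\beta<0.09$, it follows that
\[
\pm\bigl(Y(s+\beta)-Y(s)\bigr)\ge2r\cdot0.438\beta>2r^3\cdot0.118 .
\]
On the other hand, Lemma~\ref{lem:sums} gives
\[
|Z(s)-Y(s)|\le2\eta r|\sin\sigma|+2\cdot0.029r^3\le2r^3\left(\frac{\sin0.73}8+0.029\right)<2r^3\cdot0.113 .
\]
This proves (B4).
\end{proof}

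\section{The completion of the proof of Theorem~\ref{thm:main}}\label{sec:end}

We first show that the barriers with the largest value of $r$ surround the trapping region.

\begin{proposition}\label{prop:start}
For every balanced pair with $r=0.55$ we have $S\subset\inte K_Y$.
\end{proposition}

\begin{proof}
By (B1), $\Gamma_Y(s+\varphi-\theta/2)=\Pi(Z(s),W(s))$, where
\[
W(s)=\frac{Y(s+\varphi-\frac\theta2)+Y(s+\varphi+\frac\theta2)}2=b+2\re\sum_{j=1}^9\cos\frac{j\theta}2\,e^{ij\varphi}Y_je^{ijs}.
\]
We show that the curve $(Z,W)$ avoids the hexagon $H$. For this we compare it with
\begin{align*}
Z^*(s)&=-0.279+1.1\cos s-0.054\cos2s+0.123\sin2s-0.006\cos3s-0.017\sin3s,\\
W^*(s)&=-0.279+0.059\cos s-1.036\sin s+0.062\cos2s-0.107\sin2s\\
&\qquad+0.015\cos3s-0.003\sin3s .
\end{align*}

Lemma~\ref{lem:coef} gives $1.3198\le q_0\le1.3246$, so $|b+0.279|\le0.0022$. In $Z$, replace $b$ by $-0.279$, replace $p$ by $p^*$ in $\gamma_2$ and $\gamma_3$, and drop the harmonics $j\ge10$. The error is at most $0.0022+0.0134+0.0019+0.0001=0.0176$. Rounding the coefficients costs at most $0.0011$ and produces $Z^*$.

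In $W$, first replace $Y_j$ by $Z_j$ for all $j\ge2$. By Lemma~\ref{lem:sums} this costs at most $0.0097$. Then make the same replacements as for $Z$, at a cost of $0.0176$. What remains are three harmonics with amplitudes at most $1.0585$, $0.1342$ and $0.0181$, multiplied by $\cos(j\theta/2)e^{ij\varphi}$. By \eqref{eq:psi} and \eqref{eq:theta}, $|\psi-0.057|\le0.01$ and $\theta\le0.565$. So for $j=1,2,3$ the number $\cos(j\theta/2)$ lies in
\[
0.98\pm0.02,\qquad0.922\pm0.078,\qquad0.83\pm0.17,
\]
respectively. Replace it by the midpoint, and replace $\psi$ by $0.057$. By \eqref{eq:polar} the error is at most
\[
1.0585\cdot0.0224+0.1342\cdot0.0806+0.0181\cdot0.1727<0.038 .
\]
Rounding costs at most $0.0011$ and produces $W^*$. Altogether,
\begin{equation}\label{eq:err}
|Z-Z^*|\le0.019,\qquad|W-W^*|\le0.067 .
\end{equation}

In Table~\ref{tab} the circle is divided into six arcs, and a linear form $L(\xi,\zeta)$ is attached to each. In every row, the amplitudes $a_1,a_2,a_3$ of the harmonics of $L(Z^*,W^*)$ satisfy $4a_2+9a_3<1<a_1$. By Lemma~\ref{lem:uni}, applied after a shift of $s$, this function has only one local minimum per period, and its first harmonic is negative there. On the arc in question the first harmonic is positive. Hence the minimum over the arc is taken at an endpoint.

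\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
arc (degrees)&$L$&$L(Z^*,W^*)$ at the endpoints&error from \eqref{eq:err}&bound on $H$\\\hline\hline
$[-25,45]$&$\xi$&$0.603,\quad0.614$&$0.019$&$0.58$\\\hline
$[45,125]$&$-\zeta$&$1.089,\quad1.068$&$0.067$&$0.98$\\\hline
$[125,216]$&$-\xi$&$1.017,\quad1.054$&$0.019$&$0.98$\\\hline
$[216,270]$&$\zeta-0.6\xi$&$0.839,\quad0.837$&$0.079$&$0.725$\\\hline
$[270,306]$&$\zeta$&$0.692,\quad0.663$&$0.067$&$0.58$\\\hline
$[306,335]$&$\zeta+\xi$&$0.941,\quad0.944$&$0.086$&$0.843$\\\hline
\end{tabular}
\caption{Separation of the curve from $H$. The endpoint values are rounded down.}
\label{tab}
\end{table}

In each row both endpoint values exceed the sum of the last two columns. So $(Z(s),W(s))\notin H$ for all $s$. As $\Pi$ is injective, $\Gamma_Y$ does not meet the connected set $\Pi(H)$, which contains the origin. By \eqref{eq:V}, \eqref{eq:E} and \eqref{eq:Ysums},
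\[
|V_Y(t)-2Y_1e^{it}|\le\frac{0.282}{0.96}+2\cdot0.348\cdot0.55<0.68<2Y_1,
\]
so $\Gamma_Y$ winds once around the origin. Therefore $\Pi(H)\subset\inte K_Y$, and Proposition~\ref{prop:hex} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d\ge2$ and $0<\alpha\le\alpha_d$. Suppose that \eqref{eq:y} has a nonzero bounded entire solution, and let $S$ be the compact set of Section~\ref{sec:trap}. Fix $r_1\in(0,0.55)$, and let $\mathcal C$ be the connected set of Lemma~\ref{lem:cont}.

The curve $\Gamma_Y$ depends continuously on $(r,\lambda)\in\mathcal C$ in the uniform norm, and winding numbers are stable under small perturbations. Hence the disjoint sets
\[
\{(r,\lambda)\in\mathcal C:S\subset\inte K_Y\}\qquad\text{and}\qquad\{(r,\lambda)\in\mathcal C:S\not\subseteq K_Y\}
\]
are open in $\mathcal C$. By Propositions~\ref{prop:comp} and~\ref{prop:barrier} they cover $\mathcal C$. By Proposition~\ref{prop:start} the first is not empty, so it is all of $\mathcal C$.

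In particular, $S\subset K_Y$ for a balanced pair with $r=r_1$. For this pair $0<M\le\max Y\le3r_1$, by $b\le0$ and \eqref{eq:Ysums}. This is impossible when $r_1$ is small. By Lemma~\ref{lem:reduce}, $\underline\alpha$ is globally stable. The cases $d=0$ and $d=1$ are covered by \cite{FGV} and \cite{BGK}.

It remains to prove instability for $\alpha>\alpha_d$, where now $d\ge0$ is arbitrary. The eigenvalues of the linearisation at $\underline\alpha$ are the roots of $z^d(1-z)=\alpha$. A root on the unit circle satisfies $\re\frac z{z-1}=\frac12$. Hence it is simple, and
\[
\re\frac{\partial\log z}{\partial\alpha}=\frac1\alpha\re\left(d+\frac z{z-1}\right)^{-1}>0 .
\]
So, as $\alpha$ increases, roots can cross the unit circle only outwards. For $\alpha=\alpha_d$ the number $e^{i\pi/(2d+1)}$ is a root. Thus for every $\alpha>\alpha_d$ there is a root with $|z|>1$, and $\underline\alpha$ is unstable.
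\end{proof}

\end{document}
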